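\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{Lemma}{Lemma}
\newtheorem{Thm}[Lemma]{Theorem}
\newtheorem{Prop}[Lemma]{Proposition}
\newtheorem{Cor}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Defn}[Lemma]{Definition}
\newtheorem{Example}[Lemma]{Example}
\numberwithin{Lemma}{section}
\numberwithin{equation}{section}

\newcommand{\FS}{\mathfrak{S}}
\newcommand{\FA}{\mathfrak{A}}
\newcommand{\FN}{\mathfrak{N}}
\newcommand{\Fa}{\mathfrak{a}}
\newcommand{\Fb}{\mathfrak{b}}
\newcommand{\Fg}{\mathfrak{g}}
\newcommand{\Fl}{\mathfrak{l}}
\newcommand{\Fm}{\mathfrak{m}}
\newcommand{\Ft}{\mathfrak{t}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
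\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\val}{val}

\begin{document}

\title[Non-commutative finite group schemes]
{Non-commutative finite group schemes over unramified regular local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a complete unramified regular local ring whose residue field is perfect of odd characteristic $p$, for example $\ZZ_p$. We classify all finite flat group schemes over $R$, commutative or not. The connected ones are equivalent to nilpotent Breuil modules with a Lie bracket. In contrast with the Lazard correspondence, no bound on the nilpotency class is needed. A general group scheme is described by adding an action of its \'etale quotient and a linear cocycle.
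\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a perfect field of characteristic $p\geq 3$, let $W=W(k)$, and let
$$
R=W[[t_1,\ldots,t_d]],\qquad d\geq 0.
$$
We put $\FS=R[[x]]$ and $E=p-x$, so that $R=\FS/E\FS$, and we extend the Frobenius $\sigma$ of $W$ to $\FS$ by $\sigma(t_i)=t_i^p$ and $\sigma(x)=x^p$. A {\em Breuil module} is a finitely generated $p$-power torsion $\FS$-module $M$ of projective dimension at most one, with a linear map $\varphi:M\to M^{(\sigma)}$ whose cokernel is killed by $E$. It is {\em nilpotent} if $\varphi$ is nilpotent modulo the maximal ideal. By a {\em Breuil--Lie algebra} we mean a nilpotent Breuil module with an $\FS$-bilinear Lie bracket such that
$$
\varphi([a,b])=[\varphi(a),\varphi(b)].
$$

\begin{Thm}\label{Th-conn}
The category of all connected finite flat group schemes over $R$ is equivalent to the category of Breuil--Lie algebras. The equivalence preserves short exact sequences and lower central series.
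\end{Thm}

For commutative groups, which correspond to the zero bracket, this is a theorem of Lau \cite{Lau}, and we use it. It holds over every complete regular local ring of residue characteristic $p$, and it follows work of Fontaine \cite{Fo75}, Breuil \cite{Br}, Kisin \cite{Ki}, and Vasiu and Zink \cite{VZ}. The commutative theory has since been extended to very general bases \cite{ALB,MM,KM}. We know of no earlier classification of the non-commutative groups, even over $\ZZ_p$.

A {\em Lie ring scheme} is a commutative group scheme with an alternating bilinear bracket that satisfies the Jacobi identity.

\begin{Cor}\label{Co-Lazard}
Connected finite flat group schemes over $R$ are equivalent to connected finite flat Lie ring schemes over $R$. The equivalence preserves orders and is the identity on commutative groups.
\end{Cor}

In nilpotency class less than $p$, such an equivalence results from the Lazard correspondence \cite{Laz} applied to functors of points. In class $p$ the Campbell--Hausdorff formula acquires denominators, and finite $p$-groups cease to correspond to Lie rings. Every class occurs among connected group schemes over $\ZZ_p$ (Example \ref{Ex-class}), so Corollary \ref{Co-Lazard} has no counterpart for abstract $p$-groups.

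To treat general groups we show that a Breuil--Lie algebra has a unique normal form, called a {\em periodic Lie algebra}. This is a Lie algebra $D$ of finite length over $W$, graded by the non-zero periodic sequences $\xi:\ZZ\to\{0,1\}$, with a $\sigma$-linear automorphism $F$ that shifts the degrees, and a derivation $\delta:L\to T\otimes_WR$ subject to a nilpotence condition. Here $L$ and $T$ are the parts of $D$ where $\xi(0)=0$ and $\xi(0)=1$.

\begin{Thm}\label{Th-all}
The category of all finite flat group schemes over $R$ is equivalent to the category of triples $(D,H,c)$, where $D$ is a periodic Lie algebra, $H$ is a finite \'etale group scheme acting on the graded Lie algebra $D$ and commuting with $F$, and $c:H\to T\otimes_WR$ satisfies
\begin{equation}\label{Eq-cocycle}
c(hh')=c(h)+h\,c(h'),\qquad h\delta h^{-1}=\delta-\ad c(h).
\end{equation}
\end{Thm}

\subsection*{Gradings and integration}

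The grading is a variant for Breuil modules of Wintenberger's splitting of the Hodge filtration \cite{Wi}, combined with Faltings' normal form for deformations \cite[\S7]{Fa}. Since degrees take only the values $0$ and $1$, two homogeneous elements generate a Lie ring of class at most two. One can therefore attach a group $\Gamma(\Fg)$ to such a graded Lie ring $\Fg$ by commutator relations, as for Chevalley groups. Although $\delta$ is not homogeneous, it can be integrated to $\Gamma(\Fg)$ with $2$ as the only denominator. The group scheme of $D$ is then defined by a non-commutative form of Zink's equation $F_1g=g$ for the points of a display.

To see that all connected groups arise we prove two further facts. Bilinear maps of group schemes come from bilinear maps of modules, and the lower central series of a connected group scheme over $R$ is flat.

\subsection*{Complements}

The conditions \eqref{Eq-cocycle} are linear in $(\delta,c)$. Hence the deformations of any finite flat group scheme from $W$ to $R$ form an explicit $W$-module (Corollary \ref{Co-def}).

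Some restriction on the ramification is necessary: Corollary \ref{Co-Lazard} is false over $W[p^{1/p^2}]$ (Example \ref{Ex-ram}). We do not treat small ramification or the prime $2$.

\medskip

We write $J=(t_1,\ldots,t_d)\subset R$ and $\Fm=(p,J)$, and $N_R$ and $N_\FS$ denote the scalar extensions of a $W$-module $N$. Frames and windows are as in \cite{Lau}. A Breuil window is defined like a Breuil module, but with $M$ free of finite rank.

\section{Periodic modules}\label{Se-per}

Let $\Xi$ be the group of periodic maps $\xi:\ZZ\to\ZZ$, with the shift $(s\xi)(i)=\xi(i+1)$. Let $\Xi_1$ be the set of non-zero $\xi$ with values in $\{0,1\}$. If $D$ is graded by $\Xi_1$ we write $D=L\oplus T$, where $L$ and $T$ are the sums of the $D_\xi$ with $\xi(0)=0$ and $\xi(0)=1$.

\begin{Defn}
A periodic module is a finitely generated $W$-module $D$, graded by $\Xi_1$, with a $\sigma$-linear bijection $F:D\to D$ and an $R$-linear map $\delta:D_R\to D_R$, such that:
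\begin{enumerate}
\item $F(D_\xi)=D_{s\xi}$,
\item $\delta(L)\subseteq T_R$ and $\delta(T)=0$,
\item $D/pD$ has a flag of graded $F$-stable subspaces, each of which is mapped into the next smaller one by $\delta$ modulo $\Fm$.
\end{enumerate}
A multilinear map $\beta:D_1\times\dots\times D_n\to D'$ of periodic modules is a $W$-multilinear map that adds degrees and commutes with $F$ and with $1+\delta$. Homomorphisms are the case $n=1$. We call $D$ finite if it has finite length. A periodic Lie algebra is a finite periodic module with a Lie bracket that is bilinear in this sense.
\end{Defn}

A map that adds degrees vanishes when two arguments lie in $T$. So compatibility with $1+\delta$ is the Leibniz rule for $\delta$.

Let $\FA\subseteq\End_W(D)$ be the non-unital algebra generated by $p$ and the homogeneous components of all $F^i(\delta\bmod J)F^{-i}$. Condition (3) says that $\FA^b\to0$ as $b\to\infty$. It passes to submodules, quotients and extensions, and periodic modules form an abelian category.

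Let $\eps$ be the endomorphism of $D_\FS$ that is $1$ on $L$ and $E$ on $T$. We extend $F$ to a $\sigma$-linear endomorphism of $D_\FS$ and put
$$
\Psi=(1+\delta)F,\qquad M(D)=(D_\FS,\varphi),\qquad\varphi=(\Psi^\sharp)^{-1}\eps,
$$
where $\sharp$ denotes linearisation. By (3), and because the degrees are non-zero and periodic, $\varphi$ is nilpotent modulo the maximal ideal.

\subsection*{A contraction}

Fix periodic modules $D_1,\ldots,D_n,D'$ with $n\geq0$, and let $N$ be the module of all $W$-multilinear maps $D_1\times\dots\times D_n\to D'$. It is graded by $\Xi$. By transport of structure, $F$ acts on $N$, and the maps $1+\delta$ define an automorphism $U$ of $N_R$. Let $N^j$ be the sum of the $N_\xi$ with $\xi(0)=j$. Then $N^j=0$ for $j>1$, and $U-1$ strictly increases $j$. Since $\FS=E\FS\oplus R$ we have
$$
N_\FS=\Fil\oplus N^1_R,\qquad \Fil=EN^1_\FS\oplus\bigoplus_{j\leq0}N^j_\FS.
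$$
Let $q$ be the $R$-linear endomorphism of $N_\FS$ that is zero on $N^1_R$ and is $E^{-j}$ on the $j$-th component of $\Fil$. Put $\Phi=Fq$. We also write
$$
N_\FS=N_0\oplus N^+,\qquad N^+=(x,J)(N_0)_\FS\oplus\bigoplus_{\xi\neq0}(N_\xi)_\FS,
$$
and let $\pi$ be the projection to $N^+$. Both summands are stable under $\Phi$.

\begin{Lemma}\label{Le-contr}
The endomorphisms $\Phi$ and $\pi U\Phi$ of $N^+$ are topologically nilpotent.
\end{Lemma}

\begin{proof}
The first is the special case of the second where all $\delta$ vanish. Let $\Fb=(p,J,x^2)$. For $m\geq1$ we have $q(x^{2m}N_\FS)\subseteq(p,x)^{2m-1}N_\FS$. Hence $\Phi$, like $U$ and $\pi$, preserves each $\Fb^mN_\FS$, and we must prove nilpotence on the quotients, which have finite length.

As $\Phi(J^aN_\FS)\subseteq J^{pa}N_\FS$ we may assume that $J=0$. The algebras $\FA$ of $D_1,\ldots,D_n,D'$ act on $N$ and commute with each other, so they generate a topologically nilpotent algebra. Its powers define a filtration of $N$ by graded $F$-stable submodules. Passing to the successive quotients we may assume that $pN=0$ and $U=1$.

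Now $\Phi(x^mN_\FS)\subseteq x^{p(m-1)}N_\FS$, and $p(m-1)>m$ for $m\geq2$, so we may work modulo $x^2$. There $\Phi$ maps $xN$ to constants. On $N_\xi$ it is $F$ if $\xi(0)=0$ and zero otherwise. Thus a power of $\Phi$ kills $N_\xi$ for $\xi\neq0$.
\end{proof}

For $n=0$ and $D'=D$ we have $N^+=D_\FS$ and $\Fil=\eps D_\FS$ and $U\Phi\eps=\Psi$. Since $1-U\Phi$ is bijective, we get
\begin{equation}\label{Eq-coker}
D_\FS=(\eps-\Psi)D_\FS\oplus T_R.
\end{equation}

\begin{Prop}\label{Pr-rigid}
Scalar extension identifies multilinear maps of periodic modules $D_1\times\dots\times D_n\to D'$ with $\FS$-multilinear maps $M(D_1)\times\dots\times M(D_n)\to M(D')$ that commute with $\varphi$.
\end{Prop}

\begin{proof}
Let $h=\sum h_j$ with $h_j\in N^j_\FS$. Then $h$ commutes with $\varphi$ if and only if $\sum E^jh_j=UF(h)$. Equivalently, $h=q(g)$ for some $g\in\Fil$ with $g=U\Phi g$. An element of $N_0$ fixed by $F$ and $U$ is a solution, and we must show that there are no others.

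Write $g=g_0+y$ with $g_0\in N_0$ and $y\in N^+$. The element $\eta=(U-1)Fg_0$ lies in $N^1_R\subseteq N^+$, so $\Phi\eta=0$. The equation reads
$$
g_0+y=Fg_0+\eta+U\Phi y.
$$
Applying $\pi$ gives $y-\eta=\pi U\Phi(y-\eta)$, so $y=\eta$ by Lemma \ref{Le-contr}. But $y\in\Fil$ and $\Fil\cap N^1_R=0$. Hence $y=\eta=0$ and $g=g_0=Fg_0=Ug_0$.
\end{proof}

\begin{Prop}\label{Pr-normal}
The functor $D\mapsto M(D)$ is an equivalence from free periodic modules to nilpotent Breuil windows, from finite periodic modules to nilpotent Breuil modules, and from periodic Lie algebras to Breuil--Lie algebras.
\end{Prop}

\begin{proof}
Each nilpotent Breuil module is the cokernel of an isogeny of nilpotent Breuil windows \cite[\S10]{Lau}. By Proposition \ref{Pr-rigid} it therefore suffices to write a nilpotent Breuil window $M$ as $M(D)$. Assume first that $k$ is algebraically closed.

Let $\bar M=M/\Fm M$. A composition series of the \'etale $\varphi$-module $\bar M[1/x]$ induces a flag of direct summands $\bar M_j\subseteq\bar M$, which is stable under $\varphi$ and under $\psi=E\varphi^{-1}$. Let $M'$ be a successive quotient. Under the equivalence of \cite[A 1.2]{Fo90}, $M'[1/x]$ corresponds to a simple $\FF_p$-representation of the Galois group of $k((x))$. This factors through the abelian tame quotient, so its endomorphism ring is $\FF_{p^r}$, where $r$ is the rank of $M'$. If an endomorphism $h$ has a pole of order $m$ with respect to $M'$, then $h^{(\sigma)}=\varphi h\varphi^{-1}$ gives $pm\leq m+1$, so $m\leq0$. Thus $M'$ is a module over $\FF_{p^r}\otimes k[[x]]$, and $\varphi$ permutes its $r$ components cyclically. As units of $k[[x]]$ have $(p^r-1)$-th roots, there is a basis $(e_i)_{i\in\ZZ/r}$ with
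$$
\varphi(e_i)=E^{a_i}\otimes e_{i-1},\qquad a_i\in\{0,1\}.
$$
By nilpotence some $a_i$ is $1$. Give $e_i$ the degree $m\mapsto a_{i+m}$ and put $F(e_{i-1})=e_i$.

Lift these bases to the $\bar M_j$ and then to $M$. If $a_i=1$ we have $e_i=\psi(1\otimes e_{i-1})$, and we lift $e_i$ by applying $\psi$ to a lift of $1\otimes e_{i-1}$. Let $D$ be the $W$-span of the lifts, with the induced grading and $F$. We apply the preceding notation to $N=\End_W(D)$. Let $\FN\subset N_\FS$ be the ring of endomorphisms that map each $\bar M_j$ into $\bar M_{j-1}$. Then $\varphi\eps^{-1}$ is integral and
$$
\varphi=((gF)^\sharp)^{-1}\eps\qquad\text{with }g\in1+\FN.
$$
The powers $\FN^m$ tend to zero. Each is a sum of modules $J^aN'_\FS$ with $N'\subseteq N$ graded and $F$-stable. So $\FN^m$ is stable under $q$ and $F$ and is compatible with both decompositions of $N_\FS$. Moreover $1-\Phi$ is surjective on $\FN^m$: on $\FN^m\cap N^+$ by Lemma \ref{Le-contr}, and on $\FN^m\cap N_0$ because $k$ is algebraically closed.

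Suppose that $g=1+\delta_m+y$ with $\delta_m\in\FN\cap N^1_R$ and $y\in\FN^m$. Write $y=(1-\Phi)(z+\eta)$ with $z\in\FN^m\cap\Fil$ and $\eta\in\FN^m\cap N^1_R$. The change of basis $1+q(z)$ replaces $g$ by
$$
(1+z)^{-1}g(1+\Phi z)\equiv1+\delta_m+\eta\mod\FN^{m+1}.
$$
In the limit $g=1+\delta$ with $\delta\in\FN\cap N^1_R$, and $M=M(D)$.

For general $k$, the base change of $M$ to $W(\bar k)[[t,x]]$ is $M(\bar D)$ for some $\bar D$. By Proposition \ref{Pr-rigid}, $\Gal(\bar k/k)$ preserves the submodule $\bar D$ with its grading, $F$ and $\delta$. The projection $\bar D\to(M/(x,J)M)\otimes_WW(\bar k)$ is an equivariant bijection. Hence $\bar D$ descends to its module of invariants $D$, and $M=M(D)$.
\end{proof}

\section{Points of commutative groups}

A {\em test algebra} is a finite $R$-algebra without $p$-torsion. Finite flat $R$-schemes and their morphisms are determined by points in test algebras. For a local test algebra $A$ let
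$$
\WW(A)=W(k_A)\oplus\hat W(\Fm_A)\subset W(A)
$$
be Zink's ring \cite{Zi01}; the elements of $\hat W(\Fm_A)$ are the Witt vectors with components in $\Fm_A$ tending to zero. This ring has no $p$-torsion. Let $f$ and $v$ be its Frobenius and Verschiebung, and let $\II_A=v\WW(A)$. All definitions extend to products of local test algebras.

By \cite[\S\S6, 7]{Lau} there is a ring homomorphism $\varkappa:\FS\to\WW(R)$ over $R$ with $f\varkappa=\varkappa\sigma$, $\varkappa(t_i)=[t_i]$ and $\varkappa(x)=[p]$, and $u=v^{-1}\varkappa(E)$ is a unit. We put $f_1=u^{-1}v^{-1}$, so that $\varkappa$ is a strict homomorphism of frames. By \cite[Theorem 7.2]{Lau} it induces an equivalence on windows.

For a periodic module $D$ let
$$
P_A=D\otimes_W\WW(A),\qquad Q_A=(L\otimes_W\WW(A))\oplus(T\otimes_W\II_A).
$$
These are exact functors of $D$. Let $\iota:Q_A\to P_A$ be the natural map, which need not be injective. We define $F_0,F_1:Q_A\to P_A$ by
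$$
F_0(l\otimes a+t\otimes b)=Fl\otimes f(a)+Ft\otimes f_1(b),\qquad F_1=(1+\delta)F_0.
$$
Here and later, elements of $R\subset\FS$ act through $\varkappa$.

Let $D$ be free. Then $(P_R,Q_R,F_1)$ is the base change of the window of $M(D)$. The display attached to $M(D)$ in \cite{Lau} has the operator $uF_1$; it is isomorphic to ours by multiplication with $\prod_{i\geq0}f^i(u)$, which converges as $u-1\in\hat W(\Fm)$. Let $X$ be its formal $p$-divisible group and write $X(A)=\varprojlim X(A/\Fm_A^n)$. There is an exact sequence
\begin{equation}\label{Eq-Zink}
0\to Q_A\xrightarrow{\iota-F_1}P_A\to X(A)\to0.
\end{equation}
Indeed, with $\hat W(\Fm_A)$ in place of $\WW(A)$ this is the limit of the sequences of \cite[Theorem 81]{Zi02}, and over $W(k_A)$ the map $\iota-F_1$ is bijective by nilpotence.

Now let $D$ be finite. Write $D=D_2/D_1$ with $D_i$ free, and let $G(D)$ be the kernel of the isogeny $X_1\to X_2$. Its order is $p$ to the power of the length of $D$. By \cite[\S10]{Lau} and Proposition \ref{Pr-normal}, {\em the functor $D\mapsto G(D)$ is an equivalence from finite periodic modules to commutative connected finite flat group schemes over $R$.}

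\begin{Lemma}\label{Le-points}
For finite $D$, the group $G(D)(A)$ is the kernel of $\iota-F_1:Q_A\to P_A$. For $z\in P_A$, the functor
$$
B\mapsto\{w\in Q_B\mid(\iota-F_1)w=z\}
$$
on test algebras over $A$ is represented by a $G(D)$-torsor over $A$.
\end{Lemma}

\begin{proof}
Lift $z$ to $P_A(D_2)$ and let $\bar z$ be its image in $X_2(A)$. The snake lemma applied to \eqref{Eq-Zink} identifies the functor with the fibre of $X_1\to X_2$ over $\bar z$.
\end{proof}

In particular, $D\mapsto G(D)$ preserves short exact sequences.

\subsection*{Geometric points}

Let $\OO$ be the ring of integers in an algebraic closure $\bar K$ of $K=W[1/p]$, viewed as an $R$-algebra by $t_i\mapsto0$. For a finite flat group scheme $G$ over $R$ put $V(G)=G(\OO)$, and write $V(D)=V(G(D))$. Since $G$ is \'etale over the connected scheme $\Spec R[1/p]$, the order of $V(G)$ is that of $G$, and homomorphisms and flat closed subgroups are determined by their effect on $V$.

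For the rest of this section let $R=W$. We map $\FS$ to $W(\OO^\flat)$ by $x\mapsto[p^\flat]$, where $\OO^\flat=\varprojlim\OO/p$ has fraction field $C^\flat$ and $\val(p^\flat)=1$. The valuation of a vector or matrix is the least valuation of its entries. For finite $D$ put
$$
V^\flat(D)=\{m\in D\otimes W(\OO^\flat)\mid\eps m=\Psi m\}.
$$
The equation has no non-zero solution in $D\otimes(W(C^\flat)/W(\OO^\flat))$, as one sees by reducing to $pD=0$ and comparing valuations. So $V^\flat(D)$ is the representation of $\Gal(\bar K/K(p^{1/p^\infty}))$ attached to the \'etale $\varphi$-module $M(D)[1/x]$ by Fontaine's exact tensor equivalence \cite[A 1.2]{Fo90}.

Assume that $pD=0$. Let $Y$ be the matrix whose columns are an $\FF_p$-basis of $V^\flat(D)$. Then $\sigma(Y^{-1})=Y^{-1}\varphi^{-1}$ with $\val(\varphi^{-1})\geq-1$, whence
\begin{equation}\label{Eq-val}
\val(Y^{-1})\geq-1/(p-1).
\end{equation}

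The following comparison map is that of \cite{Lau2}. We include a direct proof of its bijectivity. Let $B=\varinjlim\WW(\OO_{K'})$, where $K'$ runs through the finite extensions of $K$ in $\bar K$. The kernel of $B/p\to\OO/p$ has square zero and $\OO^\flat$ is perfect. So $\OO^\flat\to\OO/p$ lifts uniquely to a homomorphism from $W(\OO^\flat)$ to the $p$-adic completion of $B$. It commutes with Frobenius and with the Galois group. It extends $\varkappa$, and we denote it by the same letter. For $m\in V^\flat(D)$ with components $l$ in $L$ and $t$ in $T$ put
$$
\tau(m)=\varkappa(l)+\varkappa(E)\varkappa(t)\in\varinjlim Q_{\OO_{K'}}.
$$
Then $\iota\tau(m)=\varkappa(\eps m)$ and $F_1\tau(m)=\varkappa(\Psi m)$, so $\tau(m)\in V(D)$.

\begin{Lemma}\label{Le-tau}
The map $\tau:V^\flat(D)\to V(D)$ is bijective.
\end{Lemma}

\begin{proof}
Both sides are exact in $D$ and have the same order, so it suffices to prove injectivity when $pD=0$. If $m\neq0$ then $\val(m)\leq1/(p-1)$ by \eqref{Eq-val}, and $\val(\Psi m)\leq p/(p-1)$. It is thus enough to show that $\OO^\flat\to B/p$ does not kill $(p^\flat)^{p/(p-1)}$. Its image is $[y]$ for some $y\in\OO$ of valuation $p/(p-1)$. Suppose that $[y]=pw$ with $w=(w_0,w_1,\ldots)\in B$. Then $w$ maps to zero in $W(\bar k)$, so $w_n\to0$. On the other hand,
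$$
\sum_{i=0}^np^iw_i^{p^{n-i}}=y^{p^n}/p.
$$
By induction $\val(w_n)=1/(p-1)$ for all $n$. Indeed, for $n\geq1$ the term with $i=n-1$ has valuation $n+1/(p-1)$, while the earlier terms and the right hand side have larger valuation. This is a contradiction.
\end{proof}

Let $\omega:Q_A\to L\otimes_WA$ be the map induced by $\WW(A)\to A$.

\begin{Lemma}\label{Le-HT}
Let $D$ be finite. For every non-zero linear form $\lambda:L\to k$ there is a $g\in V(D)$ with $\lambda\omega(g)\neq0$ in $\OO/p$. If $G(D)=\Spec A$ and $g$ is the universal point, the map $\Hom_W(A,W)\to L$ defined by $\omega(g)$ is surjective.
\end{Lemma}

\begin{proof}
For the first assertion we may replace $D$ by $D/pD$. Extend $\lambda$ by zero on $T$. By \eqref{Eq-val} we have $\val(\lambda Y)\leq1/(p-1)<1$, so $g=\tau(m)$ works for some column $m$ of $Y$. If the second assertion failed, some $\lambda\neq0$ would vanish on the image. Then $\lambda\omega(g)=0$ in $A/p$, contrary to the first.
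\end{proof}

\section{Bilinear maps}

We return to general $R$. A multilinear map $\beta$ of finite periodic modules induces multilinear maps on $Q_A$ and $P_A$ which commute with $\iota$, $F_0$ and $F_1$. Hence it induces a multilinear map of group schemes $G(\beta)$. For related results on displays and on Dieudonn\'e modules over fields see \cite{He}.

\begin{Prop}\label{Pr-bil}
\begin{enumerate}
\item If the values of $\beta$ span the periodic module $D''$, the values of $G(\beta)$ on $\OO$-points generate $V(D'')$. In particular, $G(\beta)=0$ implies $\beta=0$.
\item Every bilinear map $b:G(D_1)\times G(D_2)\to G(D_3)$ has the form $G(\beta)$.
\end{enumerate}
\end{Prop}

\begin{proof}
For (1) we may assume that $R=W$. The assertion follows from Lemma \ref{Le-tau}, because $\tau$ commutes with $\beta$ and Fontaine's equivalence is an exact tensor functor.

We prove (2) first for $R=W$. By the same equivalence, $b$ comes from a bilinear map $h:M(D_1)\times M(D_2)\to M(D_3)[1/x]$ that commutes with $\varphi$. By Proposition \ref{Pr-rigid} it suffices to show that $h$ has no pole. The $\FS$-module $M'$ generated by $M(D_3)$ and the values of $h$ is finitely generated and stable under $\Theta=E^2\eps^{-1}\Psi$. We claim that any such module equals $M(D_3)$. Using the filtration $\FA^iD_3$ and the induced filtration of $M'$, we may assume that $pD_3=0$ and $\delta=0$. Suppose that $m\in M'$ has the maximal pole order $n\geq1$, with leading coefficient $a\in D_3$. If $Fa\notin L_3$ then $\Theta m$ has pole order $pn-1>n$, which is impossible. So $Fa\in L_3$, and $\Theta m$ has pole order $pn-2\geq n$ and leading coefficient $Fa$. Repeating this gives $F^ia\in L_3$ for all $i\geq1$. This is impossible since the degrees are non-zero and periodic.

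For general $R$ we now have a bilinear map $\beta$ of periodic modules over $W$ that induces $b$ modulo $J$. We must show that
$$
\eta=\delta\beta-\beta(\delta\,\cdot,\cdot)-\beta(\cdot,\delta\,\cdot)\in\Hom_W(L_1\otimes L_2,T_3)\otimes_WR
$$
is zero. Assume that $\eta\equiv0$ modulo $J^n$ for some $n\geq1$. Let $A$ be the coordinate ring of $G(D_1)\times G(D_2)$ modulo $J^{n+1}$, let $(g_1,g_2)$ be the universal point, and let $\Fa=J^nA$. Both $A$ and $A/\Fa$ are test algebras. As $\beta$ commutes with $\iota$ and $F_0$, and $F_0g_i=(1-\delta)\iota g_i$, the element $z=b(g_1,g_2)-\beta(g_1,g_2)$ of $Q_A(D_3)$ satisfies
\begin{equation}\label{Eq-obstr}
(\iota-F_1)z=\eta(\iota g_1,\iota g_2).
\end{equation}
Over $A/\Fa$ the right hand side vanishes, so there $z$ is a point of $G(D_3)$. This point is zero modulo the nilpotent ideal generated by $J$. It is therefore zero, since $G(D_3)$ is \'etale after inverting $p$. Thus $z$ has coefficients in $\hat W(\Fa)$.

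As $\Fa^2=0$, we have $D_3\otimes\hat W(\Fa)=\bigoplus_{i\geq0}D_3\otimes v^i[\Fa]$ as a $\WW(A)$-module, and $\WW(A)$ acts on $[\Fa]\cong\Fa$ through $A$. The component of $z$ with $i=0$ lies in $L_3\otimes[\Fa]$. The map $F_1$ kills this component and lowers the other indices by one. The right hand side of \eqref{Eq-obstr} is the element $\eta(\omega g_1,\omega g_2)$ of $T_3\otimes[\Fa]$. Looking at the highest component of $z$ we find that $z\in L_3\otimes[\Fa]$, and then that $\eta(\omega g_1,\omega g_2)=0$. Now
$$
\Fa=(J^n/J^{n+1})\otimes_WA_1\otimes_WA_2,
$$
where $A_i$ is the coordinate ring of $G(D_i)$ modulo $J$. Applying linear forms on $A_1$ and $A_2$ and using Lemma \ref{Le-HT} gives $\eta\equiv0$ modulo $J^{n+1}$.
\end{proof}

Consequently, periodic Lie algebras are equivalent to connected finite flat Lie ring schemes over $R$.

\section{The lower central series}

From now on group schemes need not be commutative. We write $\gamma_1\supseteq\gamma_2\supseteq\dots$ for the lower central series of a group or a Lie algebra. If $G$ is connected then $V(G)$ is a $p$-group, hence nilpotent.

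\begin{Lemma}\label{Le-dense}
Let $G$ be a connected finite flat group scheme over $W$. If a closed subgroup $C\subseteq G_k$ contains the image of $G(\OO)\to G_k(\OO/p)$, then $C=G_k$.
\end{Lemma}

\begin{proof}
We may assume that $k$ is algebraically closed. The assertion is stable under extensions, and schematic closures over $W$ are flat. So we may assume that $G=G(D)$ is commutative. If $C\neq G_k$, some non-trivial homomorphism $\chi$ from $G_k$ to $\GG_m$ or $\GG_a$ is trivial on $C$.

In the first case $\chi$ is non-trivial on the multiplicative part of $G_k$, which lifts to a diagonalisable subgroup of $G$. Some $\OO$-point is then mapped to the reduction of a root of unity $\zeta\neq1$, and $\zeta\not\equiv1$ modulo $p$ because $p$ is odd.

In the second case we use that $\Hom(G_k,\GG_a)=\Lie(G_k^\vee)$ is the kernel of $\Lie(X_{2,k}^\vee)\to\Lie(X_{1,k}^\vee)$. The space $\Lie(X_{i,k}^\vee)$ is dual to the Hodge filtration $L_i/pL_i$, so the kernel has the dimension of $L/pL$. By Lemma \ref{Le-HT} the map $\lambda\mapsto\lambda\omega$ from $\Hom(L,k)$ to $\Hom(G_k,\GG_a)$ is injective, hence bijective. So $\chi=\lambda\omega$, and the same lemma shows that $\chi$ does not vanish on $C$.
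\end{proof}

\begin{Prop}\label{Pr-central}
Let $G$ be a connected finite flat group scheme over $R$. For each $n$ there is a flat closed normal subgroup $\gamma_nG$ with $V(\gamma_nG)=\gamma_nV(G)$.
\end{Prop}

\begin{proof}
Let $w:G^{2nm}\to G$ be the product of $m$ factors $ab^{-1}$, where $a$ and $b$ are commutators of length $n$ in independent variables. Let $w^*$ be the map of coordinate rings, and take $m$ large. Over $R[1/p]$ the image of $w$ is the \'etale normal subgroup with fibre $\gamma_nV(G)$, so $w^*$ has rank $|\gamma_nV(G)|$.

Over $k$ the schematic images of $w$ increase with $m$ and stabilise at a closed subgroup $C$, which contains the reductions modulo $p$ of all elements of $\gamma_nV(G)$. Let $G'$ be the closure of $\gamma_nV(G)$ in $G\otimes_RW$. Lemma \ref{Le-dense} gives $G'_k\subseteq C$. So the rank of $w^*$ over $k$ is at least its generic rank. Hence the cokernel of $w^*$ is free over $R$, and so is the image. The schematic image of $w$ is therefore flat. It is a normal subgroup because this holds over $R[1/p]$.
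\end{proof}

By flatness the quotients $\gamma_nG/\gamma_{n+1}G$ are commutative, and commutators make their direct sum a Lie ring scheme.

\begin{Cor}\label{Co-surj}
A homomorphism of connected finite flat group schemes over $R$ which is surjective on $V$ is faithfully flat. If it is bijective on $V$, it is an isomorphism.
\end{Cor}

\begin{proof}
The induced maps on $\gamma_n/\gamma_{n+1}$ are surjective on $V$. So they come from surjections of periodic modules and are faithfully flat. The second assertion follows by comparing orders.
\end{proof}

\section{Integration of graded Lie rings}

Let $\Fg$ be a Lie algebra over $\ZZ[1/2]$, graded by $\Xi$, with finitely many degrees, all of which lie in $\Xi_1$. An iterated bracket of homogeneous elements vanishes as soon as the supports of two of their degrees meet.

\begin{Defn}
The group $\Gamma(\Fg)$ has generators $e(a)$ for homogeneous $a\in\Fg$. The relations are $e(a)e(b)=e(a+b)$ for $a,b$ of equal degree, and
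$$
e(a)e(b)=e([a,b])e(b)e(a)\qquad\text{for all homogeneous }a,b.
$$
\end{Defn}

This is functorial for homomorphisms that preserve the degrees or shift them by $s$. If $\Fg$ is abelian then $\Gamma(\Fg)=\Fg$. Write $\Fg=\Ft\rtimes\Fl$, where the abelian ideal $\Ft$ is the part with $\xi(0)=1$ and $\Fl$ is the part with $\xi(0)=0$. For $a\in\Fl$ we denote the operator $\ad a$ on $\Ft$ by $a$.

\begin{Lemma}\label{Le-Gamma}
We have $\Gamma(\Fg)=\Ft\rtimes\Gamma(\Fl)$, where $e(a)$ acts by $1+a$. On graded homomorphisms, $\Gamma$ preserves injections, surjections and fibre products.
\end{Lemma}

\begin{proof}
For homogeneous $a,b\in\Fl$ and $z=[a,b]$ we have $za=zb=0$ on $\Ft$, and $ab=0$ if the degrees are equal. Hence the operators $1+a$ satisfy the relations of $\Gamma(\Fl)$. The presentation of $\Gamma(\Fg)$ is then a presentation of the semidirect product.

The same argument applies at every position $i\in\ZZ$. Let $r$ be a common period of the degrees, and let $\Ft_i$ be the part of $\Fg$ where $\xi(0)=\dots=\xi(i-1)=0$ and $\xi(i)=1$. By iteration, multiplication is a bijection $\Fg=\Ft_0\times\dots\times\Ft_{r-1}\to\Gamma(\Fg)$. It is natural in $\Fg$, which proves the second assertion.
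\end{proof}

We write $e:\Ft\to\Gamma(\Fg)$ for the inclusion.

\begin{Lemma}\label{Le-delta}
Let $\delta:\Fl\to\Ft$ be a derivation, not necessarily homogeneous. There is a unique automorphism $\hat\delta$ of $\Gamma(\Fg)$ which is the identity on $\Ft$ and satisfies
$$
\hat\delta(e(a))=e(\delta a+\tfrac12a\,\delta a)\,e(a)
$$
for homogeneous $a\in\Fl$. The map $\delta\mapsto\hat\delta$ is a homomorphism and is natural in $\Fg$. For $c\in\Ft$ it takes $\ad c$ to conjugation by $e(c)$.
\end{Lemma}

\begin{proof}
We must show that $e(a)\mapsto\delta a+\frac12a\,\delta a$ extends to a crossed homomorphism $\theta:\Gamma(\Fl)\to\Ft$. If $a,b$ have equal degree, then $ab=0$ and $a\,\delta b=b\,\delta a$, which gives the first relation.

For general $a,b$ put $z=[a,b]$, so that $\delta z=a\,\delta b-b\,\delta a$. On $\Ft$ we have $a^2=b^2=za=zb=0$, and thus $z\,\delta z=0$. Expanding by the rule $\theta(gg')=\theta(g)+g\theta(g')$ gives
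$$
\theta(e(a)e(b))-\theta(e(z)e(b)e(a))=(\tfrac12ab\,\delta b-z\,\delta b)-(\tfrac12ba\,\delta a+z\,\delta a).
$$
From $[b,z]=0$ we get $z\,\delta b=b\,\delta z=ba\,\delta b$, so $ab\,\delta b=2z\,\delta b$. From $[a,z]=0$ we get $z\,\delta a=a\,\delta z=-ab\,\delta a$, so $ba\,\delta a=-2z\,\delta a$. Hence the difference vanishes. The remaining assertions are checked on generators.
\end{proof}

\subsection*{The group scheme of a periodic Lie algebra}

Let $D$ be a periodic Lie algebra. Then $Q_A$ and $P_A$ are graded Lie rings as above, and $\iota$ and $F_0$ are Lie homomorphisms. We obtain two group homomorphisms
$$
\iota,F_1:\Gamma(Q_A)\to\Gamma(P_A),\qquad F_1=\hat\delta\circ\Gamma(F_0).
$$
For $c\in T_R$ we define functors on test algebras by
\begin{align*}
G(D)(A)&=\{g\in\Gamma(Q_A)\mid\iota(g)=F_1(g)\},\\
Y_c(A)&=\{g\in\Gamma(Q_A)\mid\iota(g)=F_1(g)e(c)\}.
\end{align*}
For abelian $D$ this is the earlier $G(D)$. By Lemma \ref{Le-Gamma}, the functor $D\mapsto G(D)(A)$ preserves injections and fibre products. Subalgebras and ideals of $D$ are always understood to be periodic submodules.

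\begin{Prop}\label{Pr-rep}
\begin{enumerate}
\item The functor $G(D)$ is represented by a connected finite flat group scheme of order $p^{\ell}$, where $\ell$ is the length of $D$, and $Y_c$ by a left $G(D)$-torsor.
\item If $D'\subseteq D$ is an ideal, $G(D)\to G(D/D')$ is faithfully flat with kernel $G(D')$.
\item We have $\gamma_nG(D)=G(\gamma_nD)$.
\end{enumerate}
\end{Prop}

\begin{proof}
The grading forces $D$ to be a nilpotent Lie algebra. Let $Z\subseteq D$ be a central ideal and let $\bar Y_c$ be the functor attached to $D/Z$. Lift a point of $\bar Y_c(A)$ to $g\in\Gamma(Q_A)$. Then $z=\iota(g)^{-1}F_1(g)e(c)$ lies in the central subgroup $P_A(Z)$. The points of $Y_c(B)$ above the given point are the products $gw$ with $w\in Q_B(Z)$ and $(\iota-F_1)w=z$. By Lemma \ref{Le-points} they form a $G(Z)$-torsor over $A$. Applying this to the universal point of $\bar Y_c$ proves (1) and (2) by induction.

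For (3), the defining relations of $\Gamma$ show that the groups $G(\gamma_nD)$ form a central series, and that the commutator pairing on its quotients is induced by the bracket
$$
D/\gamma_2D\times\gamma_nD/\gamma_{n+1}D\to\gamma_{n+1}D/\gamma_{n+2}D.
$$
By Proposition \ref{Pr-bil}(1) its values on $\OO$-points generate the target. Hence $V(\gamma_nD)=\gamma_nV(D)$.
\end{proof}

\section{Classification of connected group schemes}

\begin{Lemma}\label{Le-image}
Let $G'$ be a connected finite flat group scheme over $R$. Every homomorphism $G'\to G(D)$ factors through $G(D')$ for a subalgebra $D'\subseteq D$ such that $V(G')\to V(D')$ is surjective.
\end{Lemma}

\begin{proof}
Choose a minimal $D'$ through which it factors. The composite $G'\to G(D'/\gamma_2D')$ factors through the commutative group $G'/\gamma_2G'$, so it comes from a homomorphism of periodic modules. Let $D''\subseteq D'$ be the inverse image of the image of this homomorphism. Then $G'$ maps to $G(D'')$, so $D''=D'$. By Proposition \ref{Pr-rep}(3), $V(G')$ maps onto the abelianisation of the nilpotent group $V(D')$, and therefore onto $V(D')$.
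\end{proof}

We also need free objects. Let $C$ be a finite periodic module and write $\delta=\sum\delta_\nu t^\nu$ with $\delta_\nu\in\End_W(C)$. The grading and $F$ extend to the free nilpotent Lie algebra of class at most $n$ on the $W$-module $C$, and the $\delta_\nu$ extend as derivations. Let $\Lambda_n(C)$ be its quotient by the smallest graded ideal which is stable under $F$ and all $\delta_\nu$ and contains the components of degree outside $\Xi_1$. The generators of $\FA$ other than $p$ act as derivations, so the nilpotence condition for $\Lambda_n(C)$ follows from that for $C$ by the Leibniz rule. Thus $\Lambda_n(C)$ is a periodic Lie algebra with abelianisation $C$. Every homomorphism of periodic modules from $C$ to a periodic Lie algebra of class at most $n$ extends to $\Lambda_n(C)$.

\begin{Thm}\label{Th-equiv}
The functor $D\mapsto G(D)$ is an equivalence from periodic Lie algebras to connected finite flat group schemes over $R$.
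\end{Thm}

\begin{proof}
If two homomorphisms $D\to D'$ agree on $G(D)$, their equaliser has the same length as $D$, so they are equal. Given $G(D)\to G(D')$, apply Lemma \ref{Le-image} to its graph. We get a subalgebra of $D\times D'$ whose projection to $D$ is bijective on $V$, hence bijective. This subalgebra is the graph of the required homomorphism. So the functor is fully faithful.

Next we show that its essential image is closed under quotients. Let $G(D)\to G$ be faithfully flat. Lemma \ref{Le-image} applied to $G(D)\times_GG(D)$ gives a subalgebra $D'\subseteq D\times D$ with $V(D')=V(D)\times_{V(G)}V(D)$. The intersection of $D'$ with the diagonal has the length of $D$, so $D'$ contains the diagonal. Hence $I=\{a\in D\mid(a,0)\in D'\}$ is an ideal, and $V(I)$ is the kernel of $V(D)\to V(G)$. Thus $G(I)$ is the kernel of $G(D)\to G$, and $G\cong G(D/I)$.

Now let $G$ be any connected finite flat group scheme. We use induction on its class $n$, the case $n\leq1$ being known. Let $Z=\gamma_nG$. By induction $G/Z=G(\bar D)$. Let $C$ be the periodic module underlying $\bar D$, let $\Lambda=\Lambda_n(C)$, and form the central extension
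$$
1\to Z\to\tilde G\to G(\Lambda)\to1,\qquad\tilde G=G(\Lambda)\times_{G/Z}G.
$$
Since $G$ is a quotient of $\tilde G$, it suffices to treat $\tilde G$, which has class at most $n$.

By Propositions \ref{Pr-central} and \ref{Pr-bil}, the Lie ring scheme $\bigoplus_i\gamma_i\tilde G/\gamma_{i+1}\tilde G$ corresponds to a periodic Lie algebra $\tilde D$ of class at most $n$, generated by the summand $\tilde C$ with $G(\tilde C)=\tilde G/\gamma_2\tilde G$. As $G(\Lambda)$ has abelianisation $G(C)$, we get a surjection $\tilde C\to C$. Let $I$ be its kernel. Then $V(I)$ is the image of $V(Z)$ in $V(\tilde C)$, so $I$ is central in $\tilde D$ by Proposition \ref{Pr-bil}(1). The algebra $\tilde D/I$ is generated by $C$, so it is a quotient of $\Lambda$. Comparing orders we find
$$
|V(\tilde G)|/|V(I)|\leq|V(\Lambda)|=|V(\tilde G)|/|V(Z)|.
$$
Hence $V(Z)\to V(I)$ is bijective. It follows that
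$$
\tilde G\to G(\Lambda)\times_{G(C)}G(\tilde C)=G(\Lambda\times_C\tilde C)
$$
is bijective on $V$. By Corollary \ref{Co-surj} it is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th-conn} and Corollary \ref{Co-Lazard}]
Combine Theorem \ref{Th-equiv} with Propositions \ref{Pr-normal} and \ref{Pr-bil}. The additional assertions follow from Proposition \ref{Pr-rep}. For the exactness of the inverse functor, note that if $G(D)\to G(D')$ is faithfully flat, the image of $D$ has the length of $D'$.
\end{proof}

\section{Torsors and general group schemes}

Let $D$ be a periodic Lie algebra and $c\in T_R$. Let $D^c$ be obtained from $D$ by replacing $\delta$ with $\delta-\ad c$. It is again a periodic Lie algebra, because $\ad c$ vanishes on the quotients of the lower central series. By Lemma \ref{Le-delta} its operator $F_1$ is $g\mapsto e(c)^{-1}F_1(g)e(c)$. Hence right multiplication in $\Gamma(Q_A)$ makes $Y_c$ a right $G(D^c)$-torsor.

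\begin{Prop}\label{Pr-torsors}
Every left $G(D)$-torsor over $R$ is isomorphic to $Y_c$ for a unique $c\in T_R$, and the isomorphism is unique.
\end{Prop}

\begin{proof}
Consider first a free periodic module, with formal group $X$. Over either of our frames, with underlying ring $S$, extensions of the \'etale window $P=Q=S$ by a given window are classified by the cokernel of $\iota-F_1$ on that window. Base change by $\varkappa$ is an equivalence on windows. It preserves and reflects short exact sequences, because exactness can be tested modulo the maximal ideal. So it induces a bijection of these cokernels. By \eqref{Eq-coker} and \eqref{Eq-Zink}, the map $T_R\to X(R)$ is bijective.

Next let $D=D_2/D_1$ be abelian. A $G(D)$-torsor has a $k$-point, since $k$ is perfect and $G(D)$ is connected. The induced $X_1$-torsor is then trivial by formal smoothness. So we have an exact sequence
$$
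0\to G(D)(R)\to X_1(R)\to X_2(R)\to H^1(R,G(D))\to0.
$$
Thus $G(D)(R)=0$ and $H^1(R,G(D))=T_R$. By the proof of Lemma \ref{Le-points}, the class of $c$ is that of $Y_c$.

For general $D$ it follows from the central series that $G(D^c)(R)=1$, so $Y_c$ has no non-trivial automorphisms. Let $Z\subseteq D$ be a non-zero central ideal. By induction the proposition holds for $D/Z$. The $G(D)$-torsors with quotient $\bar Y_c$ are the twists of $Y_c$ by $G(Z)$-torsors. As $\bar Y_c$ has no non-trivial automorphisms, non-isomorphic $G(Z)$-torsors give non-isomorphic twists. Finally, multiplication in $\Gamma(Q_A)$ identifies the twist of $Y_c$ by the $G(Z)$-torsor of class $z$ with $Y_{c+z}$.
\end{proof}

Let us make the category of Theorem \ref{Th-all} precise. If $H$ is constant, it acts on $D$ by $W$-linear Lie automorphisms that preserve the grading and commute with $F$, and $c$ is a map satisfying \eqref{Eq-cocycle}. A morphism $(D,H,c)\to(D',H',c')$ consists of a homomorphism of periodic Lie algebras $\alpha:D\to D'$ and a homomorphism $a:H\to H'$ with
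$$
\alpha h=a(h)\alpha,\qquad\alpha(c(h))=c'(a(h)).
$$
In general the action and $c$ are Galois equivariant data of this kind over $W(k')$ and $R\otimes_WW(k')$, where $k'/k$ is a finite Galois extension that splits $H$.

\begin{proof}[Proof of Theorem \ref{Th-all}]
All constructions commute with finite extensions and automorphisms of $k$. By Galois descent we may assume that the \'etale groups are constant.

Let $(D,H,c)$ be given and let $A$ be local. By \eqref{Eq-cocycle} and Lemma \ref{Le-delta}, the formulas $gh\mapsto\iota(g)h$ and $gh\mapsto F_1(g)e(c(h))h$ define two homomorphisms
$$
\Gamma(Q_A)\rtimes H\to\Gamma(P_A)\rtimes H.
$$
Their equaliser is represented by $\coprod_hY_{c(h)}\cdot h$. This is a finite flat group scheme with identity component $G(D)$ and \'etale quotient $H$, and it is functorial in the triple.

Conversely, let $G$ be a finite flat group scheme with $G^0=G(D)$ and $G/G^0=H$. The fibre $G_h$ over $h\in H$ is a left $G^0$-torsor, so it is uniquely identified with some $Y_{c(h)}$. It is a right torsor under both $G(D)$ and $G(D^{c(h)})$, and both actions commute with the left action. This gives an isomorphism between the two groups. By Theorem \ref{Th-equiv} it comes from an isomorphism $\rho(h):D\to D^{c(h)}$. In other words, $\rho(h)$ is a graded Lie automorphism that commutes with $F$ and satisfies
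$$
\rho(h)\delta\rho(h)^{-1}=\delta-\ad c(h).
$$
It follows that $(y,y')\mapsto y\cdot\rho(h)(y')$ defines a map
$$
Y_{c(h)}\times Y_{c(h')}\to Y_{c(h)+\rho(h)c(h')}.
$$
This map is left equivariant and factors through the contracted product of $G_h$ and $G_{h'}$, which is $G_{hh'}$. By Proposition \ref{Pr-torsors} we have $c(hh')=c(h)+\rho(h)c(h')$, and the map is the multiplication of $G$. Comparing the right actions of $G^0$ gives $\rho(hh')=\rho(h)\rho(h')$. So $G$ comes from a triple.

Finally, a homomorphism $G\to G'$ between the groups of two triples induces $a:H\to H'$ and, by Theorem \ref{Th-equiv}, a unique $\alpha:D\to D'$. Its restriction $Y_{c(h)}\to Y'_{c'(a(h))}$ is equivariant for $G(\alpha)$, and so is $\Gamma(\alpha):Y_{c(h)}\to Y'_{\alpha(c(h))}$. Both targets are therefore the push-out of $Y_{c(h)}$. By Proposition \ref{Pr-torsors} we have $c'(a(h))=\alpha(c(h))$, and the two maps agree. Compatibility with the right actions gives $\alpha h=a(h)\alpha$. Hence the homomorphism comes from a unique morphism of triples.
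\end{proof}

\begin{Cor}\label{Co-def}
Let $G_0$ be a finite flat group scheme over $W$ with triple $(D,H,c_0)$. Let $Z^1$ be the $W$-module of pairs consisting of a derivation $\delta:L\to T$ and a map $c:H\to T$ that satisfy \eqref{Eq-cocycle}. The isomorphism classes of deformations of $G_0$ to $R$ are in bijection with $Z^1\otimes_WJ$.
\end{Cor}

\begin{proof}
Base change along $R\to W$ reduces $(\delta,c)$ modulo $J$ and leaves the other data unchanged. The nilpotence condition depends only on this reduction. All other conditions on $(\delta,c)$ are $W$-linear, and $J$ is flat over $W$.
\end{proof}

\section{Two examples}

\begin{Example}\label{Ex-class}
Let $D$ be the direct sum, indexed by $i\in\ZZ/n$, of copies of the Lie algebra of strictly upper triangular $n\times n$ matrices over $k$. In the $i$-th copy, let the degree of the entry $(a,b)$ be the characteristic function of $\{a-i,\ldots,b-i-1\}+n\ZZ$. Let $F$ map the $i$-th copy to the next one by $\sigma$, and let $\delta=0$. This is a periodic Lie algebra. By Proposition \ref{Pr-rep}, $G(D)$ is connected of nilpotency class $n-1$.
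\end{Example}

\begin{Example}\label{Ex-ram}
Let $R'=W[\varpi]$ with $\varpi^{p^2}=p$. The wreath product $\Delta=\ZZ/p\wr\ZZ/p$ acts faithfully on $\ZZ_p^{p^2}$. In a suitable basis its matrices are upper unitriangular modulo $p$. After conjugation by a diagonal matrix, which multiplies the entry $(i,j)$ by $\varpi^{j-i}$, they are congruent to $1$ modulo $\varpi$. So the closure $G$ of $\Delta$ in $\mathrm{GL}_{p^2}$ over $R'$ is a connected finite flat group scheme. Its generic fibre is generated by two subgroups of order $p$, and $G$ has a flat commutative subgroup that is not killed by $p$.

Suppose that Corollary \ref{Co-Lazard} held over $R'$. On both sides the monomorphisms are the generically injective maps, and orders are preserved. So the Lie ring scheme corresponding to $G$ would be generically generated by two subgroups of order $p$, and it would receive a generically injective map from a commutative group not killed by $p$. But a Lie ring generated by elements of order $p$ is killed by $p$, a contradiction.
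\end{Example}

\end{document}
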